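\documentclass{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\lt}{\triangleleft}
\newcommand{\rt}{\triangleright}

\begin{document}

\title{An optimal approximation scheme for the ground energy\\ of quantum lattice systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The ground energy of a quantum Hamiltonian with bounded finite-range interactions on a cube of $n$ sites in $\mathbb Z^D$ can be estimated within $\eps n$ by cutting the lattice into pieces, in time exponential in $\eps^{-D}$.

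We give a randomized classical algorithm that lowers the exponent $D$ to $\max\{D/2,\,D-1\}$, up to logarithmic factors, and we show that this value is optimal in every dimension under the exponential time hypothesis. No spectral gap or area law is assumed. The analysis replaces a Boltzmann density on the spectrum by the square of a polynomial of low degree.
\end{abstract}

\section{Introduction}

Let $\Lambda=\{1,\dots,N\}^D$ be a cube of $n=N^D$ sites, each carrying a Hilbert space of dimension at most $d$. We study Hamiltonians
\begin{equation}\label{eq:H}
H=\sum_{x\in\Lambda}h_x,\qquad \|h_x\|\le 1,
\end{equation}
where $h_x$ is Hermitian and acts on the sites of $\Lambda$ in $x+\{0,1\}^D$. Every Hamiltonian with bounded finite-range interactions takes this form after grouping sites and rescaling. The task is to approximate the ground energy
\[
E_0(H):=\min_{\|\psi\|=1}\langle\psi,H\psi\rangle
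\]
within $\eps n$, that is, to find the energy per site within $\eps$. We fix $D$ and $d$ and ask how the running time must depend on $\eps$.

In this paper we determine this dependence. Set
\[
\gamma_D:=\max\{D/2,\;D-1\}.
\]
We give an algorithm whose running time is exponential in $\eps^{-\gamma_D}$, up to logarithmic factors in the exponent (Theorem~\ref{thm:upper}). Under the exponential time hypothesis, $\gamma_D$ cannot be replaced by a smaller number (Theorem~\ref{thm:lower}). For example, the ground energy of any spin chain of length $n$ can be found within an additive constant in time $\exp(O(\sqrt n\log^{3/2}n))$ (Corollary~\ref{cor:chain}). For $D\ge2$, quantum systems turn out to have the same exponent as classical spin systems.

\medskip
With inverse polynomial accuracy the problem is QMA-complete, already for $D=1$ \cite{AGIK}. For fixed $\eps$ it can be solved in polynomial time, by cutting the lattice into cubes and diagonalizing each of them. The dependence on $\eps$ is then $\exp(O(\eps^{-D}))$. Bansal, Bravyi and Terhal \cite{BBT} developed this method for planar graphs of bounded degree, and approximation schemes for further classes of graphs appear in \cite{BH,Berg}. For classical spins, dynamic programming inside each cube gives $\exp(O(\eps^{1-D}))$. Entanglement prevents a direct use of that argument for quantum systems.

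Faster algorithms are known for chains that have a spectral gap, an area law or few low-lying states \cite{LVV,Huang,ALVV}. Without such assumptions one may turn to the Gibbs state at inverse temperature $\beta\approx1/\eps$. Kuwahara, Alhambra and Anshu \cite{KAA} showed that, for chains, it has a matrix product approximation whose bond dimension grows with $\beta$ roughly like $\exp(\beta^{2/3})$. Their algorithm, however, takes time exponential in $\beta$. To our knowledge, the worst-case exponent $D$ had not been lowered in any dimension.

\medskip
One step of our analysis follows an argument from polynomial optimization. De Klerk and Laurent \cite{dKL} bounded Lasserre's measure-based hierarchy \cite{Las} by taking the Boltzmann density of simulated annealing, whose mean is known to be small \cite{KV}, and replacing it by a sum-of-squares polynomial whose degree is tied to the temperature. We apply this idea to a spectral measure of $H$. There a density $p^2$ corresponds to the vector $p(H)\phi$, and a low degree forces this vector to use only a small subspace of a given region. That subspace can be computed without knowing the rest of the system.

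Two further ingredients come from work on gapped chains. Truncating the energy and counting words in $H^m$ by their least used cut are due to Arad, Kitaev, Landau and Vazirani \cite{AKLV}. Merging blocks along a tree, sampling at random and repairing the sample with a polynomial in $H$ is the scheme of Arad, Landau, Vazirani and Vidick \cite{ALVV}. What we add is a compression step that needs no gap and has a controlled cost in energy, a schedule that makes this step effective in every dimension, and matching lower bounds.

\medskip
Section~\ref{sec:sub} recalls the cutting bound and the use of subspaces. Section~\ref{sec:boltz} passes from Boltzmann densities to squares of polynomials. The main results are stated and proved in Section~\ref{sec:main}, and Section~\ref{sec:concl} compares the exponents and lists some remaining questions.

\section{Upper bounds from subspaces}\label{sec:sub}

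Logarithms are natural, and the constants in $O(\cdot)$ depend only on $D$ and $d$. The entries of the $h_x$ have rational real and imaginary parts, and $|H|$ is the bit size of the input. An operator on some tensor factors is identified with its extension by the identity. The bound to be improved is the following.

\begin{theorem}[Folklore, cf.\ \cite{BBT}]\label{thm:cut}
For $H$ as in \eqref{eq:H}, one can compute $E_0(H)$ within $\eps n$ in time $|H|^{O(1)}\exp(O(\eps^{-D}))$.
\end{theorem}

Indeed, partition the lattice into cubes of side $R$. At most $Dn/R$ terms meet more than one cube. Deleting them changes $E_0$ by at most $Dn/R$ and leaves separate matrices of order at most $d^{R^D}$.

Our algorithm begins in the same way, but it never writes down these matrices. For a nonzero subspace $\cS$, let $H|_\cS$ denote the compression of $H$ to $\cS$. We call the nonnegative number $E_0(H|_\cS)-E_0(H)$ the \emph{loss} of $\cS$. If $\cS$ is a tensor product of subspaces, then each term of $H$ compresses to an operator of no larger norm, acting only on the factors that it meets.

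The following lemma discards the high energies of one subsystem. It is a simple form of the truncation in \cite{AKLV} and requires no locality.

\begin{lemma}\label{lem:trunc}
Let $H=H_1\otimes I+I\otimes H_2+V$ with Hermitian summands and $\|V\|\le s$, and let $\ell\ge1$. Let $P$ be the spectral projector of $H_1$ for the eigenvalues at most $E_0(H_1)+(\ell+2)s$. Then the range of $P\otimes I$ has loss at most $s/\ell$.
\end{lemma}

\begin{proof}
Write $P$ for $P\otimes I$, put $E=E_0(H_1)+E_0(H_2)$, and let $E'$ be the ground energy of the compression to the range of $P$. A product of ground vectors shows that $E'\le E+s$. On the range of $I-P$, the compression of $H$ is at least $E+(\ell+2)s-s\ge E'+\ell s$. Moreover $\|PH(I-P)\|=\|PV(I-P)\|\le s$. For a unit vector $\psi$ with $\|(I-P)\psi\|=z$, we obtain
\[
\langle\psi,H\psi\rangle-E'\ge \ell s z^2-2sz\ge -s/\ell. \qedhere
\]
\end{proof}

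\section{Bounds from Boltzmann densities}\label{sec:boltz}

Let $\mu$ be a probability measure on $[0,B]$ with $\mu(\{0\})\ge e^{-\kappa}$. For a temperature $t>0$, define
\[
Z_t:=\int e^{-x/t}\,d\mu(x),\qquad dP_t(x):=Z_t^{-1}e^{-x/t}\,d\mu(x).
\]
The first lemma is the analogue of the annealing bound of Kalai and Vempala \cite{KV}, with $\kappa$ in the role of the dimension.

\begin{lemma}\label{lem:anneal}
We have $Z_t\ge e^{-\kappa}$ and $\mathbb E_{X\sim P_t}[X]\le\kappa t$.
\end{lemma}

\begin{proof}
The atom at $0$ gives the first inequality. By Jensen's inequality,
$\mathbb E[X/t]\le\log\mathbb E[e^{X/t}]=-\log Z_t\le\kappa$.
\end{proof}

In \cite{dKL} the exponential is approximated by its Taylor polynomial. We need the shorter Chebyshev expansion (see \cite{SV}), and we include the standard proof.

\begin{lemma}\label{lem:cheb}
For real numbers $0<m\le2b$ there is a real polynomial $p_0$ of degree at most $m$ with
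\[
|p_0(y)-e^{-b(1-y)}|\le2e^{-m^2/(4b)}\qquad\text{for all }y\in[-1,1].
\]
\end{lemma}

\begin{proof}
Let $Y$ be the difference of two independent Poisson variables of mean $b/2$. Then $\mathbb E\cos(Y\vartheta)=e^{-b(1-\cos\vartheta)}$. Hence $e^{-b(1-y)}=\mathbb E\,T_{|Y|}(y)$, where $T_j$ is the Chebyshev polynomial of degree $j$. Let $p_0$ be the part of this expectation with $|Y|\le m$. The error is at most $\Pr(|Y|>m)$. For $|u|\le1$ we have $\mathbb Ee^{uY}=e^{b(\cosh u-1)}\le e^{bu^2}$, and Markov's inequality with $u=\pm m/(2b)$ gives the claim.
\end{proof}

Together the two lemmas give a square density with small mean. Estimates of this order are known for the Lanczos method \cite{KW} and for Lasserre's univariate bounds \cite{SL}.

\begin{theorem}\label{thm:sos}
Let $0<\Delta\le B/4$ and $\kappa\ge\log(12B/\Delta)$. There is a real polynomial $p$ of degree at most $2\kappa\sqrt{B/\Delta}$ such that
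\[
\int p^2\,d\mu>0\qquad\text{and}\qquad\int x\,p(x)^2\,d\mu(x)\le\Delta\int p^2\,d\mu.
\]
\end{theorem}

\begin{proof}
Set $t=\Delta/(2\kappa)$, $b=B/(4t)$ and $m=2\kappa\sqrt{B/\Delta}$. Then $m/(2b)=2\sqrt{\Delta/B}\le1$ and $m^2/(4b)=2\kappa$. By Lemma~\ref{lem:cheb}, the polynomial $p(x)=p_0(1-2x/B)$ is within $2e^{-2\kappa}\le1$ of $e^{-x/(2t)}$ on $[0,B]$. On this interval we therefore have
\[
|p(x)^2-e^{-x/t}|\le6e^{-2\kappa}\le\frac{\Delta}{2B}\,e^{-\kappa}\le\frac{\Delta}{2B}\,Z_t.
\]
In particular $\int p^2d\mu>0$. Since $|x-\Delta|\le B$, Lemma~\ref{lem:anneal} gives
\[
\int(x-\Delta)\,p(x)^2\,d\mu(x)\le(\kappa t-\Delta)Z_t+\frac\Delta2Z_t=0. \qedhere
\]
\end{proof}

We will take for $\mu$ the spectral measure of $H-E_0(H)$ in a unit vector $\phi$. The theorem then says that a polynomial in $H$ of degree at most $2\kappa\sqrt{B/\Delta}$ maps $\phi$ to a nonzero vector with Rayleigh quotient at most $E_0(H)+\Delta$.

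\section{Main results}\label{sec:main}

\begin{theorem}\label{thm:upper}
There is a randomized classical algorithm which, given $H$ as in \eqref{eq:H} and $\eps\in(0,1]$, computes $E_0(H)$ within $\eps n$ with probability at least $2/3$, in time
\[
|H|^{O(1)}\exp\Big(O\big(\big[\eps^{-1}\log^3(2/\eps)\big]^{\gamma_D}\big)\Big).
\]
\end{theorem}

Taking $D=1$ and $\eps=\delta/n$ gives a subexponential algorithm for all chains.

\begin{corollary}\label{cor:chain}
For $\delta\in(0,1]$, the ground energy of a chain of $n$ sites can be computed within $\delta$, with probability at least $2/3$, in time $|H|^{O(1)}\exp\big(O(\sqrt{n/\delta}\,\log^{3/2}(2n/\delta))\big)$.
\end{corollary}

For the converse we assume the randomized exponential time hypothesis (ETH). By the sparsification lemma \cite{IPZ}, it implies that no bounded-error algorithm decides satisfiability of 3-CNF formulas with $M$ clauses in time $2^{o(M)}$.

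\begin{theorem}\label{thm:lower}
Assume ETH. For every $D\ge1$ there is a local dimension $d$ such that, for every $\gamma<\gamma_D$, no randomized algorithm computes $E_0(H)$ within $\eps n$ with probability at least $2/3$ in time $|H|^{O(1)}\exp(O(\eps^{-\gamma}))$.
\end{theorem}

\subsection*{Proof of Theorem \ref{thm:upper}}

We first show how to compress a region that is surrounded by a collar of ordinary sites. Let $\ell,s\ge1$ be integers. A Hamiltonian on
\[
\cC\otimes\cW_1\otimes\cdots\otimes\cW_{\ell+1}\otimes\cE
\]
is in \emph{collar form} if it is written as a sum of Hermitian operators
\[
H=H_\cC+V_0+V_1+\dots+V_{\ell+1}+H_\cE
\]
with the following properties.
\begin{itemize}
\item The \emph{core} $\cC$ and the \emph{environment} $\cE$ have arbitrary finite dimensions, and $H_\cC$, $H_\cE$ are arbitrary Hermitian operators on them.
\item Each \emph{layer} $\cW_j$ consists of at most $s$ sites of dimension at most $d$.
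\item $V_j$ acts on $\cW_j\otimes\cW_{j+1}$, where $\cW_0=\cC$ and $\cW_{\ell+2}=\cE$, and $\|V_j\|\le s$.
\item For $1\le j\le\ell$, $V_j$ is given as a sum of at most $s$ operators on at most $2^D$ sites each.
\end{itemize}
Expanding in matrix units, we can write, for $1\le j\le\ell$,
\begin{equation}\label{eq:schmidt}
V_j=\sum_{i=1}^{r}O_{j,i}\otimes O'_{j,i},\qquad r:=s\,d^{\,2^{D+1}},
\end{equation}
with $O_{j,i}$ on $\cW_j$ and $O'_{j,i}$ on $\cW_{j+1}$. We put $\cW=\cW_1\otimes\cdots\otimes\cW_{\ell+1}$ and $\lambda=\log(e^2\ell r)$.

The next lemma adapts the counting argument of \cite{AKLV}. For us it matters that the subspace does not depend on the environment.

\begin{lemma}\label{lem:words}
Let $H$ be in collar form, let $v\in\cC$, and let $m\ge0$ be an integer. From $v$, $m$, $H_\cC$ and $V_0,\dots,V_\ell$ one can compute a subspace $\cC'\subseteq\cC$, containing $v$ and of dimension at most $\ell^2e^{\lambda m/\ell}d^{2\ell s}$, such that
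\[
p(H)(v\otimes\chi)\in\cC'\otimes\cW\otimes\cE
\]
for all $\chi\in\cW\otimes\cE$ and all polynomials $p$ of degree at most $m$. The time needed is polynomial in this dimension bound, in $\dim\cC$, in $m$ and in the size of the data.
\end{lemma}

\begin{proof}
For $1\le j\le\ell$, the operator $B_j=H_\cC+V_0+\dots+V_{j-1}$ acts on $\cC\otimes\cW_1\otimes\cdots\otimes\cW_j$. Let $\mathcal U_j$ be the set of words of length at most $m$ in the letters $B_j,O_{j,1},\dots,O_{j,r}$, with at most $m/\ell$ letters of the form $O_{j,i}$. The number of such words of a given length $m'\le m$ is
\[
\sum_{k\le m/\ell}\binom{m'}{k}r^k\le(\ell r)^{m/\ell}\sum_k\binom{m'}k\ell^{-k}\le(e\ell r)^{m/\ell}.
\]
Let $\cC'$ be the span of the vectors $(I\otimes\langle w'|)\,U\,(v\otimes|w\rangle)$, where $1\le j\le\ell$, $U\in\mathcal U_j$, and $w,w'$ run over the standard basis of $\cW_1\otimes\cdots\otimes\cW_j$. The empty word shows that $v\in\cC'$. As $m+1\le\ell e^{m/\ell}$, there are at most $\ell^2(e^2\ell r)^{m/\ell}d^{2\ell s}$ spanning vectors. They can be listed in the stated time.

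Now expand $H^{m'}$, with $m'\le m$, into words in $H_\cC,V_0,\dots,V_{\ell+1},H_\cE$. In each word, one of $V_1,\dots,V_\ell$ occurs at most $m/\ell$ times. Group the words according to the largest index $j\in\{1,\dots,\ell\}$ with this property. Membership in group $j$ depends only on the numbers of occurrences of $V_j,\dots,V_\ell$. Within this group the letters $H_\cC,V_0,\dots,V_{j-1}$ can therefore be summed back into $B_j$. So the sum of the group is a sum of words in $B_j,V_j,\dots,V_{\ell+1},H_\cE$, each with at most $m/\ell$ letters $V_j$.

After inserting \eqref{eq:schmidt}, each such word becomes a sum of operators $U\otimes U'$, where $U\in\mathcal U_j$ and $U'$ acts on $\cW_{j+1}\otimes\cdots\otimes\cE$. Each of these maps $v\otimes\chi$ into $\cC'\otimes\cW\otimes\cE$.
\end{proof}

\begin{proposition}[Compression]\label{prop:compress}
Let $H$ be in collar form and let $q=\dim\cC$. From $H_\cC$ and $V_0,\dots,V_\ell$ alone one can compute a random nonzero subspace $\cC'\subseteq\cC$ with
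\[
\log\dim\cC'\le2^{-D-1}\log q+O(\ell s),
\]
such that the expected loss of $\cC'\otimes\cW\otimes\cE$ is $O\big(s\log^2(2\ell s)/\ell\big)$. This takes one diagonalization of $H_\cC$ and $(qe^{\ell s})^{O(1)}$ arithmetic operations.
\end{proposition}

\begin{proof}
Fix the parameters
\[
\theta=2^{-D-2},\quad B=12\ell s,\quad Q=12\ell^2,\quad\kappa=\log(4Q^2q^2),\quad
\Delta=\frac{48s\lambda^2}{\theta^2\ell},\quad m=\Big\lfloor\frac{\theta\kappa\ell}{\lambda}\Big\rfloor.
\]
Then $m=\lfloor2\kappa\sqrt{B/\Delta}\rfloor$. Also $12B/\Delta\le3\ell^2\le e^\kappa$.

\emph{Construction.} Let $\cC_0$ be spanned by the eigenvectors of $H_\cC$ with eigenvalue at most $E_0(H_\cC)+(\ell+2)s$, and let $e_1,e_2,\dots$ be an orthonormal basis of $\cC_0$. Draw $\xi_1,\xi_2,\dots$ independently and uniformly from $\{1,\dots,Q\}$, and put $v=\sum_i\xi_ie_i$. Compress $H_\cC$ and $V_0$ to the core $\cC_0$, and let $\cC'\subseteq\cC_0$ be the subspace from Lemma~\ref{lem:words}. Then
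\[
\log\dim\cC'\le\theta\kappa+2\log\ell+2\ell s\log d=2^{-D-1}\log q+O(\ell s),
\]
and the bound on the number of operations follows as well.

\emph{Truncation.} For the analysis only, define $\cE_0\subseteq\cE$ from $H_\cE$ in the same way as $\cC_0$. Let $\widetilde H$ be the compression of $H$ to $\cC_0\otimes\cW\otimes\cE_0$. It is in collar form, and two applications of Lemma~\ref{lem:trunc} give
\[
E_0(\widetilde H)\le E_0(H)+2s/\ell.
\]
The spectra of the compressions of $H_\cC$ and $H_\cE$ each have width at most $(\ell+2)s$, and $\|\sum_jV_j\|\le(\ell+2)s$. So the spectrum of $\widetilde H$ has width at most $4(\ell+2)s\le B$. In particular the loss never exceeds $2s/\ell+B$. If $\Delta>B/4$, this is less than $2s/\ell+4\Delta$, which proves the claim. Assume from now on that $\Delta\le B/4$.

\emph{Overlap.} Fix a unit ground vector $\psi=\sum_ie_i\otimes\psi_i$ of $\widetilde H$. Choose $i_0$ with $\|\psi_{i_0}\|\ge q^{-1/2}$ and set $\chi=\psi_{i_0}/\|\psi_{i_0}\|$. In the sum
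\[
\langle\psi,v\otimes\chi\rangle=\sum_i\xi_i\langle\psi_i,\chi\rangle,
\]
the coefficient of $\xi_{i_0}$ is at least $q^{-1/2}$. Once the other $\xi_i$ are fixed, at most one value of $\xi_{i_0}$ makes the modulus of the sum smaller than $\frac12q^{-1/2}$. Since $\|v\|^2\le qQ^2$, the unit vector $\phi=v\otimes\chi/\|v\|$ satisfies $|\langle\psi,\phi\rangle|^2\ge e^{-\kappa}$ with probability at least $1-1/Q$.

\emph{Cooling.} On this event, apply Theorem~\ref{thm:sos} to the spectral measure of $\widetilde H-E_0(\widetilde H)$ in $\phi$. We get a polynomial $p$ of degree at most $m$ such that $p(\widetilde H)\phi$ is nonzero and has Rayleigh quotient at most $E_0(\widetilde H)+\Delta$. By Lemma~\ref{lem:words}, this vector lies in $\cC'\otimes\cW\otimes\cE_0$. The expected loss is thus at most $2s/\ell+\Delta+B/Q=3s/\ell+\Delta$.
\end{proof}

We now apply Proposition~\ref{prop:compress} to larger and larger cubes with thinner and thinner collars. This keeps the loss per site of the same order at every scale.

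\medskip\noindent
\emph{The scales.} Let $A$ be the smallest power of $4$ that is at least $C\eps^{-1}\log^3(2/\eps)$, where $C$ is a large constant. Put
\[
R_i=2^{i+2}\sqrt A,\qquad\ell_i=A/R_i,\qquad s_i=2^{D+1}D\,R_i^{D-1}.
\]
If $N\le R_0$ we diagonalize $H$ directly. This is within the time bound, because $\gamma_D\ge D/2$. Otherwise let $J$ be the smallest index with $R_J\ge\min\{N,A\}$. Then $J=O(\log A)$, and $\ell_0\ge\dots\ge\ell_J\ge1$ are integers. Add sites of dimension one until the side of the lattice is a multiple of $R_J$. This multiplies the number of sites by at most $2^D$.

Partition the lattice into nested cubes of sides $R_0,\dots,R_J$, the cubes of levels $0,\dots,J$. Delete the terms that meet more than one cube of level $J$. There are none if $N\le R_J$, and otherwise there are at most $Dn/A$.

The \emph{core region} of a cube of level $i$ is what remains after removing its $\ell_i+1$ outer layers of sites. It is nonempty, since $2(\ell_i+1)\le\sqrt A<R_i$. As $\ell_i$ decreases with $i$, it contains the core regions of all subcubes.

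\medskip\noindent
\emph{The algorithm.} We process the cubes one at a time, in order of increasing level. We maintain a subspace for each maximal core region processed so far, and we compress the Hamiltonian to the tensor product of these subspaces and of all remaining sites.

When a cube of level $i$ is reached, the current Hamiltonian is in collar form with parameters $\ell_i,s_i$. Here $\cC$ is the current space of the core region, $\cW_j$ consists of the sites at sup-distance $j$ from that region, and $\cE$ is the current space of everything outside the cube. To check this, note that the layers have not been compressed, and that a term meets at most two consecutive members of $\cW_0,\dots,\cW_{\ell_i+2}$. Assign a term that meets a layer to $V_j$, where $j$ is the smallest index it meets. A layer has at most $2DR_i^{D-1}$ sites, so it meets at most $s_i$ terms, as required.

We replace $\cC$ by the subspace $\cC'$ of Proposition~\ref{prop:compress}. When all cubes have been processed, we diagonalize the compressed Hamiltonian of each cube of level $J$ and return the sum of the smallest eigenvalues.

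\medskip\noindent
\emph{The error.} Conditionally on the earlier steps, a cube of level $i$ has expected loss
\[
O\big(s_i\log^2(2\ell_is_i)/\ell_i\big)=O\big(R_i^D\log^2A/A\big).
\]
There are $O(n/R_i^D)$ such cubes and $O(\log A)$ levels. The total expected loss is therefore $O(n\log^3A/A)$, which is at most $\eps n/10$ for large $C$. Losses are nonnegative, so with probability at least $2/3$ the total loss is at most $3\eps n/10$. The deleted terms contribute at most $\eps n/10$.

\medskip\noindent
\emph{The dimensions.} For $0\le i\le J$ we have $4\sqrt A\le R_i\le A$, and hence
\[
\ell_is_i=O(A\,R_i^{D-2})=O(A^{\gamma_D}).
\]
Let $y_i$ be the largest value of $\log\dim\cC$ at level $i$, before compression. Then $y_0\le R_0^D\log d=O(A^{\gamma_D})$. A core region of level $i+1$ consists of $2^D$ core regions of level $i$ and $O(\ell_is_i)$ other sites. Thus
\[
y_{i+1}\le2^D\big(2^{-D-1}y_i+O(\ell_is_i)\big)+O(\ell_is_i)=\tfrac12y_i+O(A^{\gamma_D}).
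\]
It follows that $y_i=O(A^{\gamma_D})$ for all $i$. Every matrix that occurs, also in the final diagonalizations, has order $\exp(O(A^{\gamma_D}))$.

\medskip\noindent
\emph{Finite precision.} For each current core we store $H_\cC$ and the compressions of the terms that leave the core region. Apart from the final eigenvalue computation, only two operations are not rational: diagonalizing $H_\cC$ and normalizing an orthogonal basis of $\cC'$. For the first it suffices to find a unitary that makes the off-diagonal part smaller than $1/A$ in norm, which Jacobi's method does in polynomial time.

At the start, and after each of these two operations, we replace the stored matrices by Hermitian rational matrices within distance $O(1/A)$ and with $O(A^{\gamma_D})$ bits per entry. We keep the norms of the terms at most $1$, and after the first operation we make $H_\cC$ exactly diagonal. The space $\cC'$ is then found by exact rational linear algebra. Proposition~\ref{prop:compress} allows arbitrary $H_\cC$ and $V_0$, so it applies to the rounded data. A rounding at level $i$ moves the ground energy by $O(s_i/A)$. All roundings together move it by $O(n\log A/A)\le\eps n/10$. This completes the proof of Theorem~\ref{thm:upper}.\qed

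\subsection*{Proof of Theorem \ref{thm:lower}}

We use the PCP theorem of quasi-linear size, in its bounded-degree form.

\begin{theorem}[Dinur \cite{Dinur}, building on Ben-Sasson and Sudan \cite{BS}]\label{thm:pcp}
There are constants $c>0$ and $g$, an alphabet $\Sigma=\{0,1\}^\sigma$, and a polynomial-time map with the following property. It sends a 3-CNF formula with $M$ clauses to a directed graph on $L\le M(\log M)^{O(1)}$ vertices, of degree at most $g$, with a constraint in the form of a subset of $\Sigma\times\Sigma$ on each edge. If the formula is satisfiable, then some assignment $a\in\Sigma^L$ satisfies all constraints. Otherwise every assignment violates at least $cL$ of them.
\end{theorem}

We may add isolated vertices, increasing $L$ by a constant factor, at the cost of changing $c$. From such a graph we will construct, in polynomial time, a Hamiltonian \eqref{eq:H} with fixed $d$ and a number $\eps$ such that
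\begin{equation}\label{eq:goal}
\eps^{-\gamma_D}\le L(\log L)^{O(1)},\qquad
E_0(H)=0\ \text{ if satisfiable},\qquad E_0(H)\ge3\eps n\ \text{ otherwise}.
\end{equation}
An algorithm with exponent $\gamma<\gamma_D$ would then decide the formula in time $2^{o(M)}$. So \eqref{eq:goal} proves the theorem.

\medskip\noindent
\textbf{The case $D\ge2$.} Classical spins suffice here, and the argument is a wiring construction in the spirit of Marx \cite{Marx}. Take $L=R^{D-1}$ and identify the vertices with the grid $\Gamma=\{1,\dots,R\}^{D-1}$. By K\"onig's edge colouring theorem, the edges split into $g$ classes, each of which is a partial injection of $\Gamma$. Extend each class to a permutation. Every permutation of $\Gamma$ is a product of $T=O(R)$ rounds of disjoint transpositions of neighbouring points, and these can be found efficiently \cite{ACG}.

Each site of $\Gamma\times\{0,\dots,T\}$ holds $g+1$ symbols from $\Sigma$, one for each class and one stationary symbol. The symbols of a class are joined into tracks that follow the rounds of its permutation. The stationary symbols are joined into straight tracks. We impose a unit penalty in each of the following cases:
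\begin{itemize}
\item the symbols at a site $(i,0)$ are not all equal;
\item two consecutive symbols on a track differ;
\item for an edge $(i,j)$, the symbol of its class and the stationary symbol at $(j,T)$ violate its constraint.
\end{itemize}
A satisfying assignment gives energy zero. Conversely, read an assignment from the stationary symbols at the sites $(i,0)$. A violated edge $(i,j)$ triggers a penalty at $(i,0)$, on its own track, on the stationary track of $j$, or at $(j,T)$. Each penalty is charged by at most $g$ edges. In the unsatisfiable case the energy is therefore at least $cL/g$. After padding to a cube and rescaling, we have $n=O(R^D)$, and \eqref{eq:goal} holds with $\eps$ of order $1/R$.

\medskip\noindent
\textbf{The case $D=1$.} A classical wire across a cut carries only one symbol. Instead we let about $L$ labelled messengers share the chain. Diffusing particles were used to carry information along a chain by Gottesman and Hastings \cite{GH}, and our encoding of an assignment is similar to that of \cite{BT}. We first use blocks of $O(\log L)$ qubits, and afterwards pass to sites of fixed dimension.

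Take $L=2^k$ and identify the vertices both with $\{0,1\}^k$ and with the positions $1,\dots,L$ of the blocks. Block $x$ holds a symbol $a_x\in\Sigma$ and a \emph{slot}. A basis state of the slot, called its \emph{content}, is a pair $(i,z)$ of a label $i\in\{0,1\}^k$ and a string $z$ of $\sigma+1$ bits. We fix distinct strings for the symbols of $\Sigma$ and for an extra symbol $\emptyset$, and we write $(i,a)$ and $(i,\emptyset)$ for the corresponding contents. Let $H_1$ be the sum of the following projectors.
\begin{enumerate}
\item[(a)] For $1\le x<L$, the projector $(I-W)/2$, where $W$ swaps the slots $x$ and $x+1$.
\item[(b)] For $1\le x\le k$, the projector $(I-W)/2$, where $W$ flips bit $x$ of the label in slot $x$ if $z=\emptyset$.
\item[(c)] For each $i$, the projector $(I-W)/2$, where $W$ exchanges the contents $(i,\emptyset)$ and $(i,a_i)$ of slot $i$.
\item[(d)] For each $i$, the projector onto the event that slot $i$ has label $i$ and $z\notin\{\emptyset,a_i\}$.
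\item[(e)] For each edge $(i,j)$, the projector onto the event that slot $j$ has a content $(i,a)$, with $a\in\Sigma$, for which $(a,a_j)$ violates the constraint.
\end{enumerate}

\begin{lemma}\label{lem:messenger}
If the constraints are satisfiable, then $E_0(H_1)=0$. Otherwise $E_0(H_1)\ge c'/(kL)$ for a constant $c'>0$.
\end{lemma}

\begin{proof}
All terms preserve the symbols $a_x$, so we may fix them. Call the $2L$ contents $(i,\emptyset)$ and $(i,a_i)$ \emph{valid}. If $a$ satisfies all constraints, put every slot in the uniform superposition of the valid contents. This state is annihilated by all terms.

Suppose now that $a$ violates at least $cL$ constraints, and let $F$ be the set of tails of the violated edges. Then $|F|\ge cL/g$. Let $\psi$ be a unit vector of energy $E$. Let $\Pi_{x,y}$ be the projector onto content $y$ in slot $x$, and put $u_x(y)=\|\Pi_{x,y}\psi\|$. If $W\Pi_{x,y}W=\Pi_{x',y'}$ for one of the involutions $W$ above, then
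\[
|u_x(y)-u_{x'}(y')|\le\|\Pi_{x,y}(W\psi-\psi)\|.
\]
The squares of the right-hand sides, summed over $y$, equal $4\langle\psi,\frac12(I-W)\psi\rangle$.

The terms (a) thus give $\sum_{x,y}(u_{x+1}(y)-u_x(y))^2\le4E$. Put $u=u_1$, a unit vector indexed by the contents. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:osc}
\sum_y\max_x\,(u_x(y)-u(y))^2\le4LE.
\end{equation}
The terms (b)--(e) give inequalities for the various $u_x$, with right-hand side $O(E)$. We use \eqref{eq:osc} to replace each $u_x$ by $u$. A given content occurs $O(k)$ times in the inequality from (b), and at most once in each of the others. With $i^{x}$ denoting the label $i$ with bit $x$ flipped, we obtain
\begin{align*}
\sum_{x\le k}\sum_i\big(u(i,\emptyset)-u(i^{x},\emptyset)\big)^2&=O(kLE),&
\sum_i\big(u(i,\emptyset)-u(i,a_i)\big)^2&=O(LE),\\
\sum_{y\text{ not valid}}u(y)^2&=O(LE),&
\sum_{i\in F}u(i,a_i)^2&=O(LE).
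\end{align*}
Let $\bar u$ be the mean of the numbers $u(i,\emptyset)$. The Laplacian of the hypercube has spectral gap $2$, so the first bound gives $\sum_i(u(i,\emptyset)-\bar u)^2=O(kLE)$. By the next two bounds, $u$ is within distance $O(\sqrt{kLE})$ of the vector that equals $\bar u$ on the valid contents and $0$ elsewhere. Hence
\[
1\le\bar u\sqrt{2L}+O(\sqrt{kLE}).
\]
The last bound gives $\bar u\sqrt{|F|}=O(\sqrt{kLE})$. Since $|F|\ge cL/g$, we conclude that $1=O(\sqrt{kLE})$.
\end{proof}

Let $\cG$ consist of the gates NOT, CNOT, Toffoli, SWAP and controlled-$Z$. Every term of $H_1$ has the form $(I-W)/2$, where $W$ is a diagonal sign matrix in cases (d) and (e). We regard each $W$ as acting on two adjacent blocks. It is then a product of $O(k)$ gates from $\cG$. This is clear in case (a). In the other cases $W$ is, up to NOT gates, a product of $O(1)$ multiply controlled NOT or $Z$ gates within one block. A multiply controlled NOT takes $O(k)$ gates if one further qubit, in an arbitrary state, may be borrowed \cite[Section 7]{Barenco}, and the second block supplies such qubits. A multiply controlled $Z$ is the commutator of a controlled-$Z$ involving a borrowed qubit and a multiply controlled NOT onto that qubit.

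It remains to reduce the local dimension. We use clocks on a line, as in \cite{AGIK}, but we give each term its own clock. The overhead then does not depend on $L$.

\begin{lemma}\label{lem:clock}
Let $H_1=\sum_e(I-W_e)/2$ act on a chain of $L$ blocks of $b\ge3$ qubits. Assume that each $W_e$ is a Hermitian unitary on two adjacent blocks, given as a product of at most $T$ gates from $\cG$, and that each block takes part in $O(1)$ terms. Then one can construct in polynomial time a Hamiltonian $H$ of the form \eqref{eq:H}, with $D=1$, fixed $d$ and $n\le L(bT)^{O(1)}$, such that $E_0(H)=0$ if $E_0(H_1)=0$, and
\[
E_0(H)\ge(bT)^{-O(1)}\min\{1,E_0(H_1)\}.
\]
\end{lemma}

\begin{proof}
\emph{Instructions.} An \emph{instruction} on $2b$ qubits is the identity, the cyclic shift, or a gate from $\cG$ placed on the first three qubits. There are $O(1)$ instructions. Any adjacent transposition takes $O(b)$ of them, so each $W_e$ is a product of exactly $G$ instructions, for a common $G=O(b^2T)$.

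Give each site of a chain one data qubit. Lay out the blocks on $b$ sites each, following every block by a gap of $G+1$ sites. For a term $e$, let $D_e$ be the interval formed by its two blocks and the gap between them. Number its sites $1,\dots,w$, and continue with $w+1,\dots,w+G+1$ in the next gap. Let $I_{w+1},\dots,I_{w+G}$ be the instructions of $W_e$, in order of execution.

Each instruction can be executed by a pointer that moves down to site $1$ and back up, applying at most one gate on adjacent sites at each step. A gate instruction is applied at the turning point. For the shift, swap the data qubits $x-1,x$ for $x=w,\dots,2$ on the way down. Then swap the qubits $x,x+1$ for $x=b+1,\dots,b+G+1$ on the way up, which puts the gap qubits back in place.

\emph{Clocks.} Each term $e$ gets two tracks of its own, so every site carries $O(1)$ tracks. The \emph{lock track}, on $D_e$, holds a word $1^j0^{w-j}$ with $0\le j\le w$. The \emph{program track}, on the sites $1,\dots,w+G+1$, holds one of the words
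\begin{align*}
\rho(y)&=\lt^{\,y-1}\,\star\;\rt\cdots\rt, && w\le y\le w+G,\\
\alpha^{\nu}(x,y)&=\lt^{\,x-1}\,I_y^{\nu}\,(I_y)^{y-x}\,\rt\cdots\rt, && w<y\le w+G,\quad 1\le x\le y,\quad\nu\in\{\leftarrow,\rightarrow\}.
\end{align*}
Here $I_y$ and $I_y^\nu$ are single letters that name the instruction, so the alphabet has constant size. The word $\alpha^\nu(x,y)$ is an arm that reaches from site $y$, where the instruction is stored, to the pointer at site $x$.

The program words form a cycle. It starts at $\rho(w)$. For $y=w+1,\dots,w+G$ in turn, it passes through
\[
\alpha^{\leftarrow}(y,y),\ \dots,\ \alpha^{\leftarrow}(1,y),\ \alpha^{\rightarrow}(1,y),\ \dots,\ \alpha^{\rightarrow}(y,y),
\]
and these steps apply the gates that execute $I_y$. A \emph{finishing step} then leads to $\rho(w+G)$, and the cycle returns through $\rho(w+G-1),\dots,\rho(w)$.

A \emph{clock state} of $e$ is a lock word together with a program word, where the program word must be $\rho(w)$ unless $j=w$. The clock states form a path $j=0,\dots,w$ with the cycle attached at its end. There are $\tau=(bT)^{O(1)}$ of them. A configuration of all tracks is \emph{legal} if each term is in a clock state and no site has two lock bits equal to $1$.

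Legality is a conjunction of conditions on at most two adjacent sites. For the program track these are as follows. The first letter is $\lt$ or carries an arrow, and the last letter is $\rt$. The letter $\lt$ is followed by $\lt$, by $\star$ or by a letter with an arrow. A letter $I$ or $I^\nu$ at site $y$ is followed by $I$, or else by $\rt$ provided that $y>w$ and $I=I_y$. The letter $\star$ occurs only at sites $y\ge w$, and both $\star$ and $\rt$ are followed by $\rt$. Finally, if the lock bit at $w$ is $0$, then the program letter at $w$ is $\star$.

A \emph{move} is a step of one clock between two legal configurations. It rewrites at most two adjacent letters. In a legal configuration, whether a move or its reverse is possible can be read off from three adjacent sites. In particular, a lock bit may be raised only if the other lock bits on that site are $0$. The lock bit at $w$ may change only next to $\star$, and the program may leave $\rho(w)$ only if that bit is $1$.

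\emph{The Hamiltonian.} For each of these local rules, of which there are $O(1)$ per site, let $K$ be the partial isometry that rewrites the letters and applies the gate of the step. Let $H$ be the sum of the projectors $\frac12(K^*K+KK^*-K-K^*)$ and of one diagonal penalty for each legality condition. The span of the legal configurations is invariant under $H$, and $H\ge1$ on its orthogonal complement. It remains to study the legal subspace.

If the program word of $e$ is of type $\alpha$, let $U_e$ be the product of the gates applied since $\rho(w)$. Otherwise let $U_e=I$. In a legal configuration $c$, the terms with $U_e\ne I$ hold full locks, so their intervals $D_e$ are disjoint. Let $U(c)$ be the product of the $U_e$, and write a unit vector of the legal subspace as $\Psi=\sum_c|c\rangle\otimes U(c)\psi_c$. Then
\begin{equation}\label{eq:form}
\langle\Psi,H\Psi\rangle=\frac12\sum_{c\to c'}\|\psi_{c'}-W_{c\to c'}\psi_c\|^2,
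\end{equation}
where the sum runs over all moves, $W_{c\to c'}=W_e$ for a finishing step of $e$, and $W_{c\to c'}=I$ otherwise. If $H_1\psi=0$, then taking all $\psi_c$ equal to the same multiple of $\psi$ gives energy zero.

For the lower bound, fix a term $e$ and a legal configuration $c$. Let $\mathcal N(e)$ be the set of the $O(1)$ terms whose intervals meet $D_e$. Consider the following closed walk from $c$. Return the clocks in $\mathcal N(e)$ to $j=0$ without using a finishing step. Raise the lock of $e$, go once around its cycle, and lower the lock. Then undo the first part. This walk has length $O(\tau)$ and contains exactly one finishing step, which belongs to $e$. By the triangle and Cauchy--Schwarz inequalities, $\|W_e\psi_c-\psi_c\|^2$ is at most $O(\tau)$ times the sum of the terms of \eqref{eq:form} along the walk.

A given move is used by at most $\tau^{O(1)}$ of these walks. Indeed, the clock that moves belongs to $\mathcal N(e)$, which leaves $O(1)$ choices for $e$, and $c$ agrees with the ends of the move outside $\mathcal N(e)$. Summing over $e$ and $c$ gives
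\[
4E_0(H_1)\le4\sum_c\langle\psi_c,H_1\psi_c\rangle=\sum_{c,e}\|W_e\psi_c-\psi_c\|^2\le\tau^{O(1)}\langle\Psi,H\Psi\rangle.
\]
Finally, group the sites in pairs and divide by a constant to obtain the form \eqref{eq:H}.
\end{proof}

Apply Lemma~\ref{lem:clock} with $b,T=O(\log L)$ to the Hamiltonian of Lemma~\ref{lem:messenger}. We obtain a chain of $n\le L(\log L)^{O(1)}$ sites. Its ground energy is $0$ in the satisfiable case and at least $L^{-1}(\log L)^{-O(1)}$ otherwise. So \eqref{eq:goal} holds with $\eps=L^{-2}(\log L)^{-O(1)}$, and Theorem~\ref{thm:lower} is proved.\qed

\section{Concluding remarks}\label{sec:concl}

Table~\ref{tab} compares the exponents. The last column is the exponent of dynamic programming for classical spins. For $D\ge2$ it is optimal under ETH, since our hard instances in these dimensions are classical. In terms of the exponent, quantum interactions thus make the problem harder only for chains.

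\begin{table}[h]
\caption{The exponent $\gamma$ in the running time $\exp(\eps^{-\gamma+o(1)})$.}\label{tab}
\begin{center}
\begin{tabular}{|c|c|c|c|}\hline
Dimension & Theorem \ref{thm:cut} & Theorems \ref{thm:upper} and \ref{thm:lower} & Classical spins\\ \hline
$1$ & $1$ & $1/2$ & $0$\\ \hline
$2$ & $2$ & $1$ & $1$\\ \hline
$D\ge3$ & $D$ & $D-1$ & $D-1$\\ \hline
\end{tabular}
\end{center}
\end{table}

The power $\sqrt n$ in Corollary~\ref{cor:chain} is also optimal under ETH for $\delta=1$. To see this, place $L(\log L)^{O(1)}$ copies of the hard chain side by side. This gives $L^2(\log L)^{O(1)}$ sites and a ground energy that is either $0$ or at least $3$.

The algorithm produces a state as well as a number. The nested subspaces and the final ground vectors describe a tree tensor network of bond dimension $\exp(O(A^{\gamma_D}))$, whose energy is at most $E_0(H)+\eps n$ with probability at least $2/3$.

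The square root in Theorem~\ref{thm:sos} is essential to the argument. The Taylor polynomial used in \cite{dKL} would have degree of order $\kappa B/\Delta$. The proof of Proposition~\ref{prop:compress} would then need $\Delta$ of order at least $s$, which is already the cost of cutting the collar.

We have not determined the exact power of the logarithm in Theorem~\ref{thm:upper}, and we do not know whether the randomness can be removed. The proof also uses that the layers around a cube all have comparable size. It therefore does not extend directly to the planar graphs of \cite{BBT}.

\end{document}
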